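# Erasing Selector Variables Leads to an Exponential Query–Space Trade-Off for Quantum Decision Algorithms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Several quantum query algorithms save queries by storing a large amount of data. Lower bounds showing that such memory is necessary are known for problems with long outputs and, more recently, for a search problem with a short output. Whether any decision problem has such a trade-off has been an open question. In this paper, we answer it with an exponential gap. We give an explicit total Boolean function on $N$ bits that a deterministic algorithm computes with $O(\log^3 N)$ queries and $O(\log^2 N)$ bits of memory. For a constant $\delta>0$, every quantum algorithm for it with $\delta\log^2 N$ qubits needs $N^{\delta}$ queries. The function can be obtained by erasing selector variables from an easy family, which resembles a construction that Nakamura, Nishino, and Denzumi used for decision diagrams. Our method also shows that labeling functions of depth-robust graphs remain memory-hard against parallel quantum algorithms. For labels of $b=\Theta(\log^2 n)$ bits on $n$ nodes, we obtain the cumulative memory bound $\Omega(n^2b/\log n)$ known for classical algorithms.

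## 1 Introduction

Quantum query complexity counts the accesses that an algorithm makes to its input and ignores the number of qubits it uses. Since qubits are expensive, it is natural to ask whether the optimal number of queries can always be attained with little memory.

For problems with many outputs, the answer is known to be negative. The standard proof cuts a computation into short intervals and shows that each interval produces few correct outputs. However, a decision problem produces nothing until the last step, so this proof has no progress to count. The existence of query–space trade-offs for decision problems appears among the open problems collected by Aaronson [2].

A related question arises in cryptography. Memory-hard functions are commonly defined by repeatedly hashing along the edges of a graph. Their classical security proofs read a pebbling of the graph from the transcript of an attacker's queries. An attacker who queries in superposition leaves no transcript, and extending these proofs to such attackers has been an open problem [10].

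The functions we use for both questions resemble a construction from decision diagrams. Nakamura, Nishino, and Denzumi [21] write a hard family of sets as a union of easy families and mark each member of the union with a *selector*. The marked family has a small diagram. One operation erases the selectors, and a conditioning argument shows that the result is large under every variable order. Our lower bounds hold against algorithms whose order of access is adaptive and in superposition.

### 1.1 Related Work

Table 1 lists the lower bounds closest to ours.

**Table 1.** Lower bounds that relate queries and memory.

| Problem | Output | Algorithms | Reference |
|---|---|---|---|
| Sorting, matrix problems, linear inequalities, multiple collisions | long | quantum | [6, 7, 8, 18, 20] |
| Nested collision finding | short string | quantum | [19] |
| Graph labeling, space | one word | classical | [15, 16] |
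| Graph labeling, cumulative memory | one word | parallel classical | [4, 5] |
| Graph labeling, space | **one bit** | **quantum** | Theorem 7 |
| Graph labeling, cumulative memory | **one bit** | **parallel quantum** | Theorem 8 |

Quantum trade-offs for long outputs go back to Klauck, Špalek, and de Wolf [20]. Beame and Kornerup [7] extended such bounds to cumulative memory. Hao, Huang, and Liu [19] separated bounded from unbounded memory for a search problem with a short output. Theirs is the closest quantum result that we know.

The functions we use are not new. They are the graph labeling functions of Dwork, Naor, and Wee [15] and of Dziembowski, Kazana, and Wichs [16], and they generalize tree evaluation [13]. Alwen and Serbinenko [5] related their classical cumulative memory to parallel pebbling. Alwen, Blocki, and Pietrzak [4] bounded the pebbling cost of depth-robust graphs. Blocki, Holman, and Lee [10] studied quantum attacks on these functions through a reversible pebbling game, which models a restricted class of algorithms.

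We borrow several proof techniques. Our expansions are forms of the hybrid argument [9] and are close to the measure-and-reprogram technique [14]. Removing an $S$-qubit state at a cost of $2^S$ is due to Aaronson [1] and was applied to trade-offs in [20]. The first step of Section 3.4 is a version of the known sequentiality of hash chains [11]. Its choice of time windows and its path argument follow [4].

### 1.2 Our Contribution

First, we prove an exponential query–space trade-off for a total Boolean function (Theorem 7). It applies to every memory size from a sufficiently large multiple of $\log N$ up to a fixed power of $N$. Reducing the memory by a constant factor raises the number of queries to $N^{\Omega(1)}$, even though the algorithm with more memory is deterministic and the one with less is quantum. The bound holds on uniformly random inputs and allows intermediate measurements. To our knowledge, it is the first query–space trade-off for a decision problem against unrestricted quantum algorithms.

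Second, we prove that labeling an $(e,d)$-depth-robust graph on $n$ nodes requires cumulative memory $\Omega(edb)$ for parallel quantum algorithms, provided that $b$ is at least a constant multiple of $(n/e)\log n$ (Theorem 8). This gives memory-hard functions in the quantum random oracle model.

Both proofs write the final state as a sum of terms indexed by a few selected queries. The main new point is that the number of terms can be kept exponential only in the number of labels that a term must guess, or in a comparable quantity. Most queries need not be recorded.

## 2 Preliminaries

Logarithms have base two, and $[u]=\{1,\dots,u\}$.

### 2.1 Quantum Algorithms with Bounded Memory

The input is a table $H$ that assigns a $b$-bit word to each address $p$. A *query* acts on an address register and an answer register as

$$O_H=\sum_p |p\rangle\langle p|\otimes U_{p,H(p)},$$

where the $U_{p,y}$ are arbitrary unitaries fixed in advance. This includes queries for a whole word. It also includes the usual queries for one input bit, with the position of the bit kept in the answer register.

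An algorithm runs for $T$ rounds. In round $t$, its memory has $S_t$ qubits and contains $q_t\ge1$ disjoint p∅airs of query registers. The algorithm applies $O_H$ to every pair and then applies an arbitrary quantum channel that does not depend on $H$. A final measurement gives the output bit. Classical bits count as memory, and the numbers $S_t$ and $q_t$ are fixed in advance.

The *space* is $\max_tS_t$, and the *cumulative memory* is $\sum_tS_t$. The algorithm is *sequential* if every $q_t$ equals $1$.

We purify the initial state to a vector $\psi_0$. We replace each channel by an isometry that emits a fresh environment register, which is never touched again. The final state is then a unit vector $\psi$.

### 2.2 Labeling Functions

Let $G$ be a directed acyclic graph on a set $V$ of $n$ nodes, with a distinguished node $z$ that has no outgoing edge. Let $\Gamma(v)$ be the set of parents of $v$, and let $\Gamma(E)=\bigcup_{v\in E}\Gamma(v)$.

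The addresses are the pairs $(v,a)$ with $v\in V$ and $a\in\{0,1\}^{b|\Gamma(v)|}$. For a vector of labels $\ell\in(\{0,1\}^b)^V$, put

$$p_v(\ell)=(v,\ell_{\Gamma(v)}),$$

where the parents are listed in a fixed order. By induction along a topological order, each table $H$ has exactly one *labeling*, that is, one $\ell$ with $H(p_v(\ell))=\ell_v$ for all $v$.

**Definition 1.** The *labeling function* $f_{G,b}$ maps $H$ to the first bit of $\ell_z$, where $\ell$ is the labeling of $H$.

This is a total Boolean function of the bits of $H$. The *success probability* of an algorithm always refers to a uniformly random $H$.

**Definition 2.** A set $E\ni z$ is *rooted* if each of its nodes has a directed path to $z$ inside $E$. The graph is *$K$-branching* if every rooted set $E$ with $|E|\le K$ satisfies $|\Gamma(E)\setminus E|\ge|E|$.

**Definition 3.** The graph is *$(e,d)$-depth-robust* if a directed path with more than $d$ nodes remains after any set of at most $e$ nodes is deleted.

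## 3 Blow-Up under Bounded Memory

### 3.1 High-Level Idea

Let $\mathcal E_\ell$ be the family of tables whose labeling is $\ell$. This family is elementary, since it just fixes $n$ entries. The accepted inputs of $f_{G,b}$ form the union of the $\mathcal E_\ell$ over all $\ell$ for which $\ell_z$ begins with $1$. The hidden weighted bit function in [21] has the same form: it is a union of elementary families whose index is determined by the input itself.

We regard $\ell$ as the selector. If it is supplied with the input, membership can be checked one node at a time in very little memory. Erasing it gives $f_{G,b}$.

For the lower bound, we restore the selectors as independent random variables and condition on all but a few of them. Consider a part of the computation that does not yet depend on $\ell_u$. If it next queries an address containing $\ell_u$, it has guessed $b$ random bits, and its amplitude falls by $2^{-b/2}$. A memory of $S$ qubits can compensate for only about $S/b$ such guesses.

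Section 3.2 makes this statement precise. Sections 3.3 and 3.4 locate many guesses in sequential and parallel algorithms, respectively. Section 3.5 supplies the graphs and the upper bounds.

### 3.2 Restoring the Selectors

Choose a table $R$ and a label vector $\ell$ independently and uniformly. Obtain $H$ from $R$ by overwriting the entry at $p_v=p_v(\ell)$ with $\ell_v$, for every $v$. The labeling of $H$ is $\ell$. Each table arises from exactly $2^{bn}$ pairs $(R,\ell)$, so $H$ is uniform. All expectations below are over $(R,\ell)$.

Define

$$\Delta_v=|p_v\rangle\langle p_v|\otimes\bigl(U_{p_v,\ell_v}-U_{p_v,R(p_v)}\bigr),\qquad O^C=O_R+\sum_{v\in C}\Delta_v\quad(C\subseteq V).$$

The addresses $p_v$ are distinct. Hence $O^C$ is the query to the table in which only the entries of the nodes in $C$ are overwritten. In particular, $O^C$ is unitary and $O^V=O_H$. The operator $\Delta_v$ has norm at most $2$ and depends only on $R$, $\ell_v$, and $\ell_{\Gamma(v)}$.

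Let $\varphi$ be the final state when every query is replaced by $O^{V\setminus\{z\}}$. Since $z$ has no children, $\varphi$ does not depend on $\ell_z$, and measuring it gives the correct answer with probability $1/2$. The trace distance between two unit vectors is at most their Euclidean distance. Therefore

$$\Pr[\text{success}]\le\tfrac12+\mathbb E\|\psi-\varphi\|.\tag{1}$$

For a random vector or operator $Y$, write $\|Y\|_{\rm rms}=(\mathbb E\|Y\|^2)^{1/2}$, using the operator norm for operators. This quantity satisfies the triangle inequality and is at least $\mathbb E\|Y\|$.

A *pattern* is a sequence of consecutive rounds in which every query is replaced by some $O^C$ or some $\Delta_c$. The choices of $C$ and $c$ are fixed and do not depend on $(R,\ell)$. The operator of a pattern includes the isometries of its rounds.

**Lemma 4.** Let $M$ be the operator of a pattern with $m$ rounds and $g$ factors of the form $\Delta_c$. Let $L_0\subseteq\dots\subseteq L_m\subseteq V$ be such that round $s$ depends only on $R$ and $\ell_{L_s}$. Let $X_s$ be the set of nodes outside $L_{s-1}$ that are parents of some $c$ for which $\Delta_c$ occurs in round $s$. Put $x=\sum_s|X_s|$. Then:

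(i) If the vector $\chi$ depends only on $R$ and $\ell_{L_0}$, then $\|M\chi\|_{\rm rms}\le2^{g-bx/2}\|\chi\|_{\rm rms}$.

(ii) If the memory has $S$ qubits at the start of the pattern, then $\|M\|_{\rm rms}\le2^{S/2+g-bx/2}$.

*Proof.* Let $\chi_s$ be the vector after $s$ rounds, with $\chi_0=\chi$. By induction, it depends only on $R$ and $\ell_{L_s}$.

Suppose that round $s$ has $g_s$ factors $\Delta_c$. Let $\Pi$ be the product of their projections $|p_c\rangle\langle p_c|$, each acting on its own address register. The queries of a round act on disjoint registers, so

$$\|\chi_s\|\le2^{g_s}\|\Pi\chi_{s-1}\|.$$

Fix $R$ and all labels outside $X_s$. This fixes $\chi_{s-1}$. Two different values of $\ell_{X_s}$ give different addresses $p_c$ for at least one factor, so they give orthogonal projections $\Pi$. The average of $\|\Pi\chi_{s-1}\|^2$ over $\ell_{X_s}$ is therefore at most $2^{-b|X_s|}\|\chi_{s-1}\|^2$. Taking expectations and multiplying over the rounds proves (i).

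For (ii), use $\|M\|^2\le\sum_\chi\|M\chi\|^2$, where $\chi$ ranges over a fixed orthonormal basis of the memory, and apply (i) to each term. ∎

### 3.3 Proof for Sequential Algorithms

We first expand the computation backward from its end, to find a moment at which many labels are needed. We then expand forward from that moment, to show that these labels must be guessed.

**Theorem 5.** Let $G$ be $K$-branching. Every sequential algorithm for $f_{G,b}$ with space $S\le Kb/4$ and $1\le T\le2^{b/8}/(4n)$ queries has success probability at most $1/2+2^{1-b/8}$.

*Proof.* **Backward expansion.** A *history* of length $j$, where $1\le j\le K$, is a sequence

$$\tau=((v_1,t_1),\dots,(v_j,t_j)),\qquad T\ge t_1>\dots>t_j\ge1,$$

such that $v_i\in F_{i-1}$ for every $i$. Here

$$F_0=\{z\},\qquad E_i=\{v_1,\dots,v_i\},\qquad F_i=\Gamma(E_i)\setminus E_i\quad(i\ge1).$$

Each $E_i$ is a rooted set of size $i$, so $|F_i|\ge i$. There are at most $(nT)^j$ histories of length $j$.

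Put $t_0=T+1$. Define a vector $\psi_\tau$ by running the algorithm with the following replacements.

- Round $t_i$ uses $\Delta_{v_i}$, for $1\le i\le j$.
- Rounds strictly between $t_{i+1}$ and $t_i$ use $O^{V\setminus F_i}$, for $0\le i<j$.
- Rounds before $t_j$ use $O^{V\setminus F_j}$ if $j<K$, and use $O^V$ if $j=K$.

We claim that

$$\psi=\varphi+\sum_\tau\psi_\tau.\tag{2}$$

For this, use $O^V-O^{V\setminus F}=\sum_{v\in F}\Delta_v$ and the telescoping identity

$$A_m\cdots A_1=A'_m\cdots A'_1+\sum_{t=1}^mA'_m\cdots A'_{t+1}(A_t-A'_t)A_{t-1}\cdots A_1.$$

Apply it first to the whole run, with $F=F_0$. This gives $\varphi$ and one term for each $(v_1,t_1)$, in which the rounds before $t_1$ still use $O^V$. Apply it to those earlier rounds with $F=F_1$, and continue until the history has length $K$. This gives (2).

**Forward expansion.** Fix a history $\tau$ of length $j$, and put $k=|F_j|\ge j$. If $j<K$, we consider the pattern formed by all $T$ rounds. If $j=K$, we consider the pattern formed by rounds $t_K,\dots,T$.

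We go through this pattern in time order and maintain a set $B$, initially $F_j$. At a round that uses $\Delta_{v_i}$, we remove $\Gamma(v_i)$ from $B$. At a round that uses $O^C$, we write

$$O^C=O^{C'}+\sum_{c\in C\setminus C'}\Delta_c,\qquad C'=\{c\in C:\Gamma(c)\cap B=\emptyset\},$$

and branch over the terms. In the branch with $O^{C'}$, the set $B$ is unchanged. In a branch with $\Delta_c$, we remove $\Gamma(c)$ from $B$, which makes $B$ strictly smaller.

Thus each branch contains at most $k$ new factors $\Delta_c$, and it is determined by their rounds and nodes. There are at most $(nT+1)^k$ branches. In every branch, $B$ is empty after round $t_1$, because $F_j\subseteq\Gamma(E_j)$.

We next check that, in a fixed branch, each round is independent of the labels that remain in $B$ after that round.

- Consider round $t_i$. The parents of $v_i$ have just been removed from $B$. Also $v_i\notin B$, because $B\subseteq F_j$ and $F_j\cap E_j=\emptyset$.
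- Consider a round that originally used $O^C$ with $C=V\setminus F_i$. If $i=0$, then $B$ is empty. Otherwise, the parents of $v_{i+1},\dots,v_j$ have already been removed, so $B\subseteq\Gamma(E_i)\setminus E_j\subseteq F_i$. Hence $C\cap B=\emptyset$. The chosen term depends on labels only through nodes of $C$ whose parents are outside the updated $B$, and through those parents.

We can therefore apply Lemma 4, taking $L_s$ to be the complement of $B$ after round $s$ and $L_0=V\setminus F_j$. Each $X_s$ is the set removed from $B$ in round $s$. Thus $x=k$ and $g\le j+k$.

**Summation.** Put $P=2(nT+1)$, so that $P\le4nT\le2^{b/8}$. If $j<K$, the pattern starts from the fixed vector $\psi_0$. Lemma 4(i), summed over the branches, gives

$$\|\psi_\tau\|_{\rm rms}\le2^j\bigl(P2^{-b/2}\bigr)^k\le2^j\bigl(P2^{-b/2}\bigr)^j.$$

If $j=K$, the pattern acts on the memory part of a unit vector that depends on the input. We bound its effect by the operator norm. Lemma 4(ii) then gives the same estimate with an additional factor $2^{S/2}$.

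Since $(2nT)^j(P2^{-b/2})^j\le(P^22^{-b/2})^j\le2^{-bj/4}$, equation (2) yields

$$\|\psi-\varphi\|_{\rm rms}\le\sum_{j=1}^{K-1}2^{-bj/4}+2^{S/2-bK/4}\le2\cdot2^{-b/4}+2^{-bK/8}\le2^{1-b/8}.$$

Here we used $b\ge16$, which follows from the assumption on $T$. Now apply (1). ∎

The following lemma is proved in Section 3.5.

**Lemma 6.** There is a constant $D$ such that, for every $K\ge1$, there is an explicit $K$-branching graph of in-degree at most $D$. It consists of $K+1$ layers of at most $9K$ nodes each, and its edges join consecutive layers.

**Theorem 7.** For every sufficiently large $b$ and every integer $1\le K\le2^{b/64}$, there is an explicit total Boolean function $f$ on $N=2^{\Theta(b)}$ bits such that:

(i) a deterministic algorithm computes $f$ with $O(K^2b)$ bit queries and $O(Kb)$ bits of memory;

(ii) if a label vector is supplied with the input, a deterministic algorithm checks it and the value of $f$ with $O(K^2b)$ bit queries and $O(b)$ bits of memory;

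(iii) every sequential quantum algorithm for $f$ with at most $Kb/4$ qubits and at most $2^{b/16}=N^{\Omega(1)}$ queries has success probability at most $1/2+2^{1-b/8}$.

*Proof.* Take $f=f_{G,b}$ for the graph in Lemma 6. It has $n\le18K^2\le18\cdot2^{b/32}$ nodes, and $2^b\le N\le nb2^{Db}$. For large $b$, we have $2^{b/16}\le2^{b/8}/(4n)$, so Theorem 5 gives (iii). Parts (i) and (ii) are proved in Section 3.5. ∎

The choice $K=b$ gives the separation stated in the abstract.

### 3.4 Consideration for Parallel Queries

Theorem 5 concerns the largest amount of memory used at any one time. For memory-hard functions, one wants a bound on the memory summed over time, even when many queries are made in each round.

**Theorem 8.** Let $G$ be $(e,d)$-depth-robust, with integers $e,d\ge1$. Suppose that its nodes are $1,\dots,n$ in topological order, that $z=n$, and that all edges $(u,u+1)$ are present. If

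$$b\ge16\,(n/e)\log(4n^3),$$

then every algorithm for $f_{G,b}$ with cumulative memory at most $edb/16$ has success probability at most $1/2+2^{-b/8}$.

*Proof.* Put $P=4n^3$. Since $e,d\le n$ and $n\ge2$, we have

$$32\le P\le2^{b/16},\qquad P^n\le2^{be/16}.\tag{3}$$

An address register has at least $b$ qubits, so $S_t\ge bq_t$. Hence the total number $Q$ of queries is at most $n^2$.

**Step 1: the nodes are reached in order.** Number the queries $1,\dots,Q$. Let $W_s$ be the isometry that follows query $s$; it is the identity if the next query belongs to the same round. Let $\psi_s^u$ be the state after $s$ queries when all of them use $O^{[u]}$. Then $\psi_Q^n=\psi$ and $\psi_Q^{n-1}=\varphi$.

Define $\xi_{0,0}=\psi_0$, $\xi_{0,u}=0$ for $u>0$, and

$$\xi_{s,u}=W_s\bigl(O^{[u]}\xi_{s-1,u}+\Delta_u\xi_{s-1,u-1}\bigr),$$

where the second term is absent for $u=0$. The vector $\xi_{s,u}$ depends only on $R$ and $\ell_{[u]}$. Put $\sigma_{s,u}=\sum_{i=0}^u\xi_{s,i}$. We claim that, for all $s$ and $u$,

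$$\|\sigma_{s,u}-\psi_s^u\|_{\rm rms}\le8sn^22^{-b/2}.\tag{4}$$

This is clear for $s=0$. By (3), the right-hand side is always at most $8n^42^{-b/2}\le2^{-3b/8-1}<1$. Thus (4) for $s-1$ implies $\|\sigma_{s-1,i}\|_{\rm rms}\le2$, and hence $\|\xi_{s-1,i}\|_{\rm rms}\le4$, for every $i$.

Writing $O^{[u]}=O^{[i]}+\sum_{i<c\le u}\Delta_c$ in the $i$-th term gives

$$W_sO^{[u]}\sigma_{s-1,u}=\sigma_{s,u}+W_s\sum_{\substack{i\ge0\\ i+2\le c\le u}}\Delta_c\,\xi_{s-1,i}.$$

In each term of the last sum, $c$ has the parent $c-1\notin[i]$. Lemma 4(i), applied to this single query with $L_0=[i]$ and $L_1=V$, bounds the term by $8\cdot2^{-b/2}$. There are at most $n^2$ terms, and $W_sO^{[u]}$ is an isometry. This proves (4).

Since $\sigma_{Q,n}-\sigma_{Q,n-1}=\xi_{Q,n}$, we obtain

$$\|\psi-\varphi-\xi_{Q,n}\|_{\rm rms}\le2^{-3b/8}.\tag{5}$$

Unrolling the recursion writes $\xi_{Q,n}$ as a sum over positions $s_1<\dots<s_n$. In each term, query $s_u$ uses $\Delta_u$. Every other query uses $O^{[u]}$, where $u$ is the number of chosen positions that precede it. We call the $n$ factors $\Delta_u$ *mandatory*.

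**Step 2: expansion within windows.** Choose a residue class modulo $d$ on which the sum of the $S_t$ is at most $eb/16$. Start a *window* at round $1$ and at every later round in this class. Each window has at most $d$ rounds, and there are at most $n^2$ windows.

Let $m_w$ be the number of qubits at the start of window $w$. For the first window, we instead put $m_1=0$ and include the fixed vector $\psi_0$ in its operator. Then

$$\sum_wm_w\le eb/16,\qquad m_w\ge b\quad(w>1).\tag{6}$$

We expand each term of $\xi_{Q,n}$ separately in every window. Number the rounds of the window from $1$, and start with $L_0=\emptyset$. In round $s$, start with $X_s=\emptyset$ and process the queries in order.

- At a mandatory factor $\Delta_u$, add $\Gamma(u)\setminus L_{s-1}$ to $X_s$.
- At a factor $O^{[u]}$, put $C=\{c\in[u]:\Gamma(c)\subseteq L_{s-1}\cup X_s\}$ and branch over the terms of $O^{[u]}=O^C+\sum_{c\in[u]\setminus C}\Delta_c$. If $\Delta_c$ is chosen, add $\Gamma(c)\setminus L_{s-1}$ to $X_s$. This adds at least one new node.

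At the end of the round, put

$$L_s=L_{s-1}\cup X_s\cup\{c:\Gamma(c)\subseteq L_{s-1}\cup X_s\}.\tag{7}$$

Round $s$ depends only on $R$ and $\ell_{L_s}$, and $X_s$ is the set defined in Lemma 4.

A branch $\beta$ of a window is specified by the number of mandatory factors before the window, the positions of its own $a$ mandatory factors, and the positions and nodes of its $y$ other factors $\Delta_c$. For given $a$ and $y$, there are at most

$$(n+1)Q^a(nQ)^y\le(n+1)n^{3(a+y)}$$

branches. Let $M_\beta$ be the operator of the branch, and put $x=\sum_s|X_s|$. We have $y\le x$, and Lemma 4 gives

$$\mathbb E\|M_\beta\|\le2^{m_w/2+a+y-bx/2}.\tag{8}$$

**Step 3: every term makes more than $e$ guesses.** The vector $\xi_{Q,n}$ is a sum of products of operators $M_\beta$, with one branch for each window. Fix one product, and let $X$ be the union of all its sets $X_s$ over all windows.

Consider a directed path $u_1\to\dots\to u_h$ that avoids $X$. The mandatory factor $\Delta_{u_h}$ occurs in some round $s$ of some window, so $\Gamma(u_h)\subseteq L_{s-1}\cup X_s$. If $h>1$, then $u_{h-1}\in L_{s-1}$, because $u_{h-1}\notin X$. This node entered through the last set in (7), in a round $s'<s$ of the same window. Hence $\Gamma(u_{h-1})\subseteq L_{s'-1}\cup X_{s'}$.

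Repeating the argument gives $h$ distinct rounds in one window, so $h\le d$. Depth-robustness now forces $|X|>e$. Thus, summing over the windows of any product,

$$\sum a=n,\qquad\sum x\ge e+1.\tag{9}$$

**Step 4: summation.** For each window, define the random variable

$$Z_w=2^{-m_w/2}\sum_\beta P^{-(a+y)}\,2^{bx/2}\,\|M_\beta\|.$$

By (8) and the count of branches,

$$\mathbb EZ_w\le(n+1)\sum_{a,y\ge0}2^{-(a+y)}\le8n.$$

By Markov's inequality and a union bound, all $Z_w$ are at most $2^{b/4}$, except with probability at most $8n^32^{-b/4}\le2\cdot2^{-3b/16}$.

Suppose that they are. Bound the norm of each product by the product of the norms, and use $y\le x$, (9), (6), and (3):

$$\begin{aligned}
\|\xi_{Q,n}\|&\le P^n\bigl(P2^{-b/2}\bigr)^{e+1}\prod_w2^{m_w/2}Z_w\\
&\le2^{be/16}\cdot2^{-7b(e+1)/16}\cdot2^{b/4+3be/64}\le2^{-b/2}.
\end{aligned}$$

In the exceptional case, we use $\|\psi-\varphi\|\le2$. Together with (5), this gives

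$$\mathbb E\|\psi-\varphi\|\le4\cdot2^{-3b/16}+2^{-b/2}+2^{-3b/8}\le6\cdot2^{-3b/16}\le2^{-b/8}.$$

Now apply (1). ∎

Alwen, Blocki, and Pietrzak [4] constructed graphs of in-degree $2$ that are $(e,d)$-depth-robust with $e=\Omega(n/\log n)$ and $d=\Omega(n)$. Adding the edges $(u,u+1)$ along a topological order preserves this property. We obtain the following.

**Corollary 9.** There are a constant $c$ and $n$-node graphs of in-degree at most $3$ such that, for $b\ge c\log^2n$, computing $f_{G,b}$ with success probability $2/3$ requires quantum cumulative memory $\Omega(n^2b/\log n)$.

### 3.5 Explicit Graphs and Upper Bounds

It remains to construct the branching graphs and the classical algorithms.

*Proof of Lemma 6.* We use the expanders of Gabber and Galil [17]. For every square $w$, they give an explicit bipartite graph with two sides of size $w$ and left degree at most $5$. Every left set $A$ has at least $(1+\gamma(1-|A|/w))|A|$ neighbors, where $\gamma>0$ is an absolute constant.

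Identify the two sides and compose this graph with itself $t$ times, where $t$ is a constant with $(1+\gamma/2)^t\ge2$. No step decreases the size of a set. Each step multiplies the size by at least $1+\gamma/2$ as long as it is at most $w/2$. In the composed graph, every $A$ with $|A|\le w/4$ therefore has at least $2|A|$ neighbors. The left degree is at most $D=5^t$.

Take $w=\lceil2\sqrt K\rceil^2$, so that $4K\le w\le9K$. Form layers $0,\dots,K$ with $w$ nodes each. The parents of a node in layer $i<K$ are its neighbors in the composed graph, taken in layer $i+1$. Let $z$ be a node of layer $0$.

A rooted set $E$ with $|E|\le K$ lies in layers $0,\dots,K-1$. Applying the expansion in each layer gives $|\Gamma(E)|\ge2|E|$. Hence $|\Gamma(E)\setminus E|\ge|E|$. ∎

*Proof of Theorem 7(i) and (ii).* For (i), compute the labels from layer $K$ down to layer $0$, keeping two layers at a time. This reads $b$ bits for each of the $O(K^2)$ nodes and stores $O(Kb)$ bits.

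For (ii), treat the nodes one at a time. Read the supplied labels of $v$ and of its at most $D$ parents, and compare $H(p_v(\ell))$ with $\ell_v$. Finally, read the first bit of $\ell_z$. This takes $O(K^2b)$ queries and $O(b+\log n)=O(b)$ bits. ∎

### 3.6 Discussion

First, Theorem 7 bounds queries by a power of $N$ that is smaller than $N$. It shows that memory can change the quantum query complexity of a decision problem exponentially. It does not give a superlinear bound such as Ajtai's classical one [3], and it does not settle the trade-offs for collision finding or element distinctness.

Second, it is natural that the proof needs an upper limit on the number of queries. Cook and Mertz [12] beat the pebbling bound for tree evaluation with an algorithm that reads entire tables. In our proof, the limit enters when a factor polynomial in $nT$ is charged against each guessed label.

Third, Theorem 8 transfers the classical bound that comes from depth-robustness. It is not a reduction from quantum algorithms to pebbling for every graph. It concerns one evaluation with a memory profile fixed in advance. The factor $n/e$ in the required label length pays for the positions of the $n$ mandatory factors.

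## 4 Conclusion

We proved that erasing the selectors from a family that is easy to check can give a total Boolean function with an exponential quantum query–space trade-off. This answers the question of whether decision problems have such trade-offs. We also proved that depth-robust graphs give memory-hard functions against parallel quantum algorithms.

Two directions remain. One is to reduce the label length in Corollary 9 to $O(\log n)$ and to handle many evaluations at once. The other is to obtain trade-offs for problems such as element distinctness, where no long selector has to be guessed.

## References

[1] S. Aaronson. Limitations of quantum advice and one-way communication. *Theory of Computing* 1, 2005.

[2] S. Aaronson. Open problems related to quantum query complexity. *ACM Transactions on Quantum Computing* 2(4), 2021.

[3] M. Ajtai. A non-linear time lower bound for Boolean branching programs. *Theory of Computing* 1, 2005.

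[4] J. Alwen, J. Blocki, and K. Pietrzak. Depth-robust graphs and their cumulative memory complexity. EUROCRYPT 2017.

[5] J. Alwen and V. Serbinenko. High parallel complexity graphs and memory-hard functions. STOC 2015.

[6] A. Ambainis, R. Špalek, and R. de Wolf. A new quantum lower bound method, with applications to direct product theorems and time-space tradeoffs. *Algorithmica* 55, 2009.

[7] P. Beame and N. Kornerup. Cumulative memory lower bounds for randomized and quantum computation. ICALP 2023.

[8] P. Beame, N. Kornerup, and M. Whitmeyer. Quantum time-space tradeoffs for matrix problems. STOC 2024.

[9] C. H. Bennett, E. Bernstein, G. Brassard, and U. Vazirani. Strengths and weaknesses of quantum computing. *SIAM Journal on Computing* 26(5), 1997.

[10] J. Blocki, B. Holman, and S. Lee. The parallel reversible pebbling game: Analyzing the post-quantum security of iMHFs. TCC 2022.

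[11] K.-M. Chung, S. Fehr, Y.-H. Huang, and T.-N. Liao. On the compressed-oracle technique, and post-quantum security of proofs of sequential work. EUROCRYPT 2021.

[12] J. Cook and I. Mertz. Tree evaluation is in space $O(\log n\cdot\log\log n)$. STOC 2024.

[13] S. Cook, P. McKenzie, D. Wehr, M. Braverman, and R. Santhanam. Pebbles and branching programs for tree evaluation. *ACM Transactions on Computation Theory* 3(2), 2012.

[14] J. Don, S. Fehr, and C. Majenz. The measure-and-reprogram technique 2.0: Multi-round Fiat-Shamir and more. CRYPTO 2020.

[15] C. Dwork, M. Naor, and H. Wee. Pebbling and proofs of work. CRYPTO 2005.

[16] S. Dziembowski, T. Kazana, and D. Wichs. One-time computable self-erasing functions. TCC 2011.

[17] O. Gabber and Z. Galil. Explicit constructions of linear-sized superconcentrators. *Journal of Computer and System Sciences* 22(3), 1981.

[18] Y. Hamoudi and F. Magniez. Quantum time-space tradeoff for finding multiple collision pairs. TQC 2021.

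[19] Z. Hao, Z. Huang, and Q. Liu. On the need for (quantum) memory with short outputs. 2026.

[20] H. Klauck, R. Špalek, and R. de Wolf. Quantum and classical strong direct product theorems and optimal time-space tradeoffs. *SIAM Journal on Computing* 36(5), 2007.

[21] K. Nakamura, M. Nishino, and S. Denzumi. Single family algebra operation on BDDs and ZDDs leads to exponential blow-up. ISAAC 2024. arXiv:2403.05074.
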